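# The Jacobian Locus and the Multiple Points of the Theta Divisor

Claude

*Autonomous unpublished manuscript*

## Introduction

Our subject is the set of points of multiplicity at least $k$ on the theta divisor of a complex principally polarized abelian variety. For the Jacobian of a curve of genus $g\ge k^2$ this set is a Brill–Noether locus of dimension at least $g-k^2$. Andreotti and Mayer [A-M] proved that for $k=2$ this property characterizes Jacobians up to extra components, and so gave a weak solution of the Schottky problem. Two questions arise for $k\ge 3$. Does the same hold for the points of multiplicity $k$? And is a single point of high multiplicity perhaps enough? For intermediate Jacobians of cubic threefolds one triple point suffices [CM1]. For Jacobians of general curves we know of no earlier result on either question.

We answer the first question affirmatively for all $k$ and all $g\ge k^2$. As to the second, we prove in every genus $g\ge16$ that a general point of multiplicity $\lfloor\sqrt g\rfloor$ on the theta divisor of a general Jacobian survives only in deformations that remain Jacobians.

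## 1. Review of Earlier Work

Let $\mathcal A_g$ be the moduli space of principally polarized abelian varieties and $J_g\subset\mathcal A_g$ the closure of the locus of Jacobians. Let $\mathcal X_g$ be the moduli space of triples $(X,\Theta,x)$ with $x\in X$. Locally it is a finite quotient of $\mathbf H_g\times\mathbf C^g$, where $\mathbf H_g$ is the Siegel space. Write $\mathrm{Sing}_k\Theta$ for the set of points of multiplicity $\ge k$, and consider the closed algebraic sets
$$N^k_\ell=\{(X,\Theta):\dim \mathrm{Sing}_k\Theta\ge\ell\}\subset\mathcal A_g,\qquad S^k_g=\{(X,\Theta,x):x\in\mathrm{Sing}_k\Theta\}\subset\mathcal X_g .$$

Throughout we assume that $\rho:=g-k^2\ge0$. For the Jacobian of a curve $C$, Riemann's singularity theorem identifies $\mathrm{Sing}_k\Theta$ with
$$W=\{L\in \mathrm{Pic}^{g-1}(C):h^0(L)\ge k\}.$$
We put $L'=\omega_C\otimes L^{-1}$ and shall use the following facts.

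**(1.1) Theorem.**

i) (Kempf, Kleiman–Laksov; see [ACGH]) *For every $C$ we have $\dim W\ge\rho$.*

ii) (Gieseker [Gi], Fulton–Lazarsfeld [F-L]) *For general $C$ all Petri maps $H^0(L)\otimes H^0(L')\to H^0(\omega_C)$ are injective and $\dim W=\rho$. If $\rho>0$ then $W$ is irreducible.*

iii) (Eisenbud–Harris [E-H2]) *If $\rho=0$, the monodromy acts transitively on the finite set $W$ of a general curve.*

iv) (Eisenbud–Harris [E-H1, Thm. 4.5]) *For a general pointed curve $(C,a)$, the $L\in W$ with $h^0(L(-2a))\ge k-1$ form a set of dimension $\le\rho-k+1$. This set is empty if the bound is negative.*

In particular $J_g\subset N^k_\rho$.

**(1.2) Theorem.** (Andreotti–Mayer) *For $g\ge4$ the locus $J_g$ is an irreducible component of $N^2_{g-4}$.*

In the proof, the heat equation turns the tangent cones at double points into conormal vectors. A computation on trigonal curves then shows that these span the space $I_2(C)$ of quadrics through the canonical curve. Green [Gr] proved the spanning statement for all non-hyperelliptic curves, and Debarre [D] proved the analogue of (1.2) for Prym varieties.

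The loci with $k\ge3$ are studied in [C-G2], [G-SM] and [CM2]. Recent upper bounds for $\dim\mathrm{Sing}_k\Theta$ are in [M-P]. The result closest to ours is the following.

**(1.3) Theorem.** (Casalaina-Martin [CM1]) *The closure of the locus of intermediate Jacobians of cubic threefolds is an irreducible component of $N^3_0\subset\mathcal A_5$.*

## 2. Two Characterizations of the Jacobian Locus

From now on $k\ge3$.

**(2.1) Theorem.** *For all $g\ge k^2$ the locus $J_g$ is an irreducible component of $N^k_{g-k^2}$.*

For $g=k^2$ this says that $J_g$ is a component of the locus where $\Theta$ has at least one point of multiplicity $\ge k$.

To treat a single point in other genera, call $L\in W$ *regular* if $h^0(L)=k$ and the Petri map of $L$ is injective. The pairs $(C,L)$ with $L$ regular form a smooth family of relative dimension $\rho$ over the moduli stack of curves (see Section 3). This family is irreducible by (1.1). By Torelli's theorem, the closure $\mathcal W^k_g\subset S^k_g$ of its image has dimension $3g-3+\rho$.

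**(2.2) Theorem.** *If $k\ge4$ and $k^2\le g\le 2k^2-6$, then $\mathcal W^k_g$ is an irreducible component of $S^k_g$.*

Since $k^2+2k\le2k^2-6$ for $k\ge4$, we obtain:

**(2.3) Corollary.** *Let $g\ge16$. Then $J_g$ is the image of an irreducible component of the subset of $\mathcal X_g$ defined by*
$$\partial_z^\alpha\theta(\tau,z)=0,\qquad |\alpha|<\lfloor\sqrt g\rfloor .$$

The dimension in (2.1) cannot be lowered at will. If $g\ge 2k^2-k$, a Prym variety of dimension $g$ has $\dim\mathrm{Sing}_k\Theta\ge g-2k^2+k$ by [Ber]. Moreover, the closure of the Prym locus properly contains $J_g$ [Be]. Hence $J_g$ is not a component of $N^k_\ell$ for $0\le\ell\le g-2k^2+k$.

The proofs start from the heat equation for the partial derivatives of $\theta$, used at points of higher multiplicity by Ciliberto and van der Geer [C-G1, §4]. The tangent cone at a regular point yields only $\binom k2^2$ conormal quadrics. We obtain more from the next term of the Taylor expansion, which for double points was exploited by Kempf and Schreyer [K-S]. We compute these quadrics for curves on a quadric surface and then attach handles. For (2.2) with $\rho>0$ the tangent space is too large, and we need a second order obstruction as well.

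## 3. Multiple Points of Theta and Quadrics

Let $C$ be a connected nodal projective curve of arithmetic genus $g$. Put $V=H^0(\omega_C)$ and $T=H^1(\mathcal O_C)=V^\vee$. A line bundle $L$ of degree $g-1$ is again called regular if $U=H^0(L)$ and $U'=H^0(L')$ have dimension $k$ and $U\otimes U'\to V$ is injective. We then regard $U\otimes U'$ as a subspace of $V$.

We recall the local determinantal description, cf. [ACGH, Ch. IV]. In a family of curves and line bundles containing a regular pair $(C,L)$, the cohomology is computed near this pair by a holomorphic $k\times k$ matrix $M$ vanishing at $(C,L)$. We view $M$ as a bilinear form on $U\times U'$. Its two kernels are the spaces of sections of the bundle and of its residual, compatibly with base change. Suppose the curve is fixed and $s,t$ lie in the two kernels at some point. Then at that point
$$dM(s,t)=st\in V.\tag{1}$$

Given smooth points $c_\nu\in C$ with local coordinates $\zeta_\nu$, let $L[z]$ be the twist of $L$ by the transition functions $\exp(z_\nu/\zeta_\nu)$. Its derivative in $z_\nu$ is, up to sign, evaluation at $c_\nu$. We denote it by $\mathrm{ev}_\nu\in T$.

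Choose the $c_\nu$ so that the $\mathrm{ev}_\nu$ form a basis of $T$. By (1), the entries of $M$ are then part of a coordinate system on $z$-space. The construction works in any deformation of $C$, so $L$ extends to a family of regular bundles on the nearby curves.

If $C$ is smooth, then near $L$ we have $\theta=e\det M$ with $e$ a unit. Also $W=\{M=0\}$ is smooth at $L$, with $T_LW=(U\otimes U')^\perp$.

For $s_1,s_2\in U$ and $t_1,t_2\in U'$, we call
$$(s_1t_1)\cdot(s_2t_2)-(s_1t_2)\cdot(s_2t_1)\in \mathrm{Sym}^2V\tag{2}$$
a *minor* of $L$.

**(3.1) Definition.** Let $L_\varepsilon$ be a deformation of a regular bundle $L$ over $\mathbf C[\varepsilon]/(\varepsilon^2)$, the curve being fixed. Let $s_1,s_2$ be sections of $L_\varepsilon$ and $t_1,t_2$ sections of $L'_\varepsilon$, each pair being independent modulo $\varepsilon$. Then (2) has the form $Q_0+\varepsilon Q_1$. We let $\Sigma(L)\subset\mathrm{Sym}^2V$ be the span of all such $Q_0$ and $Q_1$. We let $\Sigma(C)$ be the sum of the $\Sigma(L)$ over all regular $L$.

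Clearly $\Sigma(L)\subset I_2(C)\cap (U\otimes U')\cdot V$.

For a choice of bases of $U$ and $U'$, let $G$ be the submanifold of $z$-space on which the first two rows and the first two columns of $M$ vanish. Over $G$ the first two vectors of each basis define holomorphic families of sections. Thus (2) gives a holomorphic map $Q_G:G\to\mathrm{Sym}^2V$.

**(3.2) Lemma.** *The space $\Sigma(L)$ is spanned by the values and first derivatives at $L$ of the maps $Q_G$. In a family of regular pairs $(C_b,L_b)$ over a manifold, there is locally a collection of holomorphic sections of the bundle $\mathrm{Sym}^2H^0(\omega_{C_b})$ whose values at every $b$ span $\Sigma(L_b)$.*

*Proof.* Given data as in (3.1), take bases beginning with the reductions of the $s_i$ and $t_j$. Then $L_\varepsilon$ is a tangent vector to $G$. The given sections differ from those over $G$ by elements of $\varepsilon U$ and $\varepsilon U'$. This changes $Q_1$ only by a combination of minors, which proves the first assertion.

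In a family, use coordinates $(b,M,p)$ in which the given bundles form the locus $M=p=0$. Each $G$ is then defined by linear equations in $M$. Take the restrictions to $M=p=0$ of the $Q_G$ and of their first derivatives along $G$ at fixed $b$. $\square$

Hence $\dim\Sigma(L)$ drops only along analytic subsets, and $\dim\Sigma(C)$ is lower semicontinuous in the classical topology.

**(3.3) Lemma.** *Let $C$ be smooth, and let $\Lambda\subset U$ and $\Lambda'\subset U'$ be pencils without base points. Then $I_2(C)\cap(\Lambda\otimes\Lambda')\cdot V\subset\Sigma(L)$.*

*Proof.* Choose bases of the pencils and put $\omega_{ij}=s_it_j$. An element of the intersection is the coefficient of $\varepsilon$ in $\det(\omega_{ij}+\varepsilon\dot\omega_{ij})$ for suitable $\dot\omega_{ij}\in V$. Regard this matrix as a map $\mathcal O^{\oplus2}\to\omega_C^{\oplus2}$ on $C[\varepsilon]$. It has determinant zero and, at each point, an invertible entry. It therefore factors through a line bundle $L_\varepsilon$ deforming $L$, and the two factors are the required sections. $\square$

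## 4. The Heat Equation to First and Second Order

Let $C$ be smooth, with period matrix $\tau_0$, and let $L$ be regular. The heat equation identifies the tangent space of $\mathbf H_g$ with $\mathrm{Sym}^2T$. Under this identification the derivative of $\theta$ along $q$ is $D_q\theta$, where $D_q$ is the second order operator with constant coefficients defined by $q$. We pair $q$ with quadrics by $\langle q,Q\rangle=D_qQ$.

Let $(\mathcal O,\mathfrak m)$ be the analytic local ring of the Jacobian at $L$. For small $(q,w)\in\mathrm{Sym}^2T\times T$, let $F(q,w)$ be the class of $\theta(\tau_0+q,\,\cdot+w)$ in $\mathcal O/\mathfrak m^k$. Then $S^k_g$ is locally given by $F=0$, and
$$F(q,w)=P\theta+\tfrac12P^2\theta+\cdots,\qquad P=D_q+\partial_w .\tag{3}$$

**(4.1) Lemma.** *If $P\theta\in\mathfrak m^k$, then $q\in\Sigma(L)^\perp$. If moreover $q=0$, then $w\in T_LW$.*

*Proof.* Let $M_0$ be the lower right block of $M$ of size $k-2$. At a point of $G$ the function $\theta$ vanishes to second order. By (1) its quadratic term there is $e\det M_0\cdot Q_G$. Hence
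$$P\theta|_G=e\det M_0\cdot\langle q,Q_G\rangle .$$
The left side has order $\ge k$ at $L$, while $\det M_0$ has order exactly $k-2$ on $G$. So $\langle q,Q_G\rangle$ has order $\ge2$, and (3.2) gives the first claim.

If $q=0$, the derivative of the polynomial $\det$ in the direction $dM(w)$ is zero. This forces $dM(w)=0$. $\square$

**(4.2) Proposition.** *Let $C$ be as in (1.1.ii). Assume either that $\rho>0$ and $\dim\Sigma(C)\ge\binom{g-2}2$, or that $\rho=0$ and $\dim\Sigma(L)\ge\binom{g-2}2$ for all $L\in W$. Then $N^k_\rho$ has dimension $\le3g-3$ at $\tau_0$.*

*Proof.* We bound the dimension of the tangent cone. A non-zero vector $q$ in this cone is the leading coefficient of an analytic arc in $N^k_\rho$ through $\tau_0$. Over the arc, the proper family of the sets $\mathrm{Sing}_k\Theta$ has a dominating irreducible component whose fibres have dimension $\ge\rho$. The special fibre of this component is non-empty. If $\rho>0$ it is all of $W$, because $W$ is irreducible of dimension $\rho$. If $\rho=0$ all points of $W$ are regular.

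Let $L$ be a regular point of this special fibre. There are solutions $(q_n,w_n)\to0$ of $F=0$ with $q_n\ne0$, such that the lines $\mathbf Cq_n$ tend to $\mathbf Cq$. Let $L+w_n'$ be a point of $W$ nearest to $L+w_n$ for a hermitian metric. Then $F(q_n,w_n)=F(0,w_n')=0$.

Normalize the vectors $(q_n,w_n-w'_n)$ and pass to a limit. We find a non-zero vector $(cq,w)\in\ker dF$ with $w$ orthogonal to $T_LW$. By the second part of (4.1) we have $c\ne0$, and by the first part $q\in\Sigma(L)^\perp$.

Thus the cone lies in a finite union of linear spaces of dimension at most $\binom{g+1}2-\binom{g-2}2=3g-3$. $\square$

For the second order we use the commutative graded algebra
$$R=\bigoplus_j R_j,\qquad R_j=\wedge^jU^\vee\otimes\wedge^jU'^\vee .$$
The matrix $M$ takes values in $R_1$, and $\det M=M^k/k!$. The $j$-th powers of elements of $R_1$ span $R_j$, and the pairing $R_j\times R_{k-j}\to R_k$ is perfect.

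Let $e_1,\dots,e_\rho$ be a basis of $T_LW$. Put $A_{ij}=\partial_{e_i}\partial_{e_j}M(L)\in R_1$, so that $A$ is the second fundamental form of $W$. For sections $s,t$ varying holomorphically along $W$, formula (1) gives
$$A_{ij}(s,t)=\langle e_j,\partial_{e_i}(st)\rangle .\tag{4}$$

**(4.3) Proposition.** *Suppose that*

a) $\dim\Sigma(L)^\perp\le3g-3+\binom{\rho+1}2$;

b) *the only symmetric complex $\rho\times\rho$ matrix $q$ with $AqAqA=0$ is $q=0$.*

*Then $S^k_g$ has dimension $\le3g-3+\rho$ at $(\tau_0,L)$.*

*Proof.* We have $\mathrm{Sym}^2T_LW\subset\Sigma(L)^\perp$. By a) there is a subspace $H\subset\mathrm{Sym}^2T$ of codimension $\le3g-3$ with $H\cap\Sigma(L)^\perp=\mathrm{Sym}^2T_LW$. Let $H'$ be a complement of $T_LW$ in $T$. It suffices to show that $0$ is an isolated zero of $F$ on $H\times H'$.

If it is not, let $(q,w)\ne0$ be the leading coefficient of an arc of zeros. Then $P\theta\in\mathfrak m^k$. By (4.1), $q=\sum q_{ij}e_ie_j$ is a non-zero element of $\mathrm{Sym}^2T_LW$.

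Let $I$ be the ideal of $W$. Since $\theta\in I^k$, the linear part of (3) vanishes identically modulo $I^{k-2}$. The quadratic part therefore vanishes modulo $I^{k-2}$ at $(q,w)$, that is,
$$P^2\theta\in\mathfrak m^k+I^{k-2}.\tag{5}$$

Use coordinates $(M,p)$, where $p_1,\dots,p_\rho$ are linear functions centred at $L$ with $\partial_{e_i}p_j=\delta_{ij}$. Give $M$ weight $2$ and $p$ weight $1$. Write $\nabla_B$ for differentiation of the variable $M$ in the direction $B\in R_1$. The terms of lowest weight of $\partial_{e_i}$ are $\partial/\partial p_i+\nabla_{(Ap)_i}$. Hence $P$ lowers weights by at most $2$, and its part of weight $-2$ is
$$P_0=\nabla_E+\sum_{i,j} q_{ij}\Big(\frac{\partial^2}{\partial p_i\partial p_j}+2\nabla_{(Ap)_i}\frac{\partial}{\partial p_j}+\nabla_{(Ap)_i}\nabla_{(Ap)_j}\Big),$$
where $E=dM(w)+\sum q_{ij}A_{ij}$.

The part of lowest weight of $\theta$ is a non-zero multiple of $\det M$, and
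$$P_0\det M=E\,\frac{M^{k-1}}{(k-1)!}+({}^tpAqAp)\,\frac{M^{k-2}}{(k-2)!}.$$
As $P\theta\in\mathfrak m^k$, we get $E=0$. The part of $P_0^2\det M$ of degree $k-3$ in $M$ and degree $2$ in $p$ is then
$$4\,({}^tpAqAqAp)\,\frac{M^{k-3}}{(k-3)!}.$$
The ideal in (5) is generated by monomials and contains no monomial of this type. So this part vanishes, which means $AqAqA=0$. This contradicts b). $\square$

## 5. Curves on a Quadric Surface

Let $\Pi_d$ denote the space of polynomials of degree $\le d$ in one variable. Let $C\subset\mathbf P^1\times\mathbf P^1$ be given by a general polynomial $f(x,y)$ of bidegree $(k+1,k+1)$. Then $C$ is smooth of genus $k^2$, and the coefficient matrix of $f$ is invertible.

Take $L=\mathcal O_C(k-1,0)$, so that $L'=\mathcal O_C(0,k-1)$. Then $U$ and $U'$ are the spaces $\Pi_{k-1}$ in $x$ and in $y$, and $V=U\otimes U'$. In particular $L$ is regular.

**(5.1) Proposition.** *For this pair $\Sigma(L)=I_2(C)$. Hence $\dim\Sigma(L)\ge\binom{k^2-2}2$.*

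Let $K$ be the kernel of the multiplication $\mathrm{Sym}^2U\to\Pi_{2k-2}$, and define $K'\subset\mathrm{Sym}^2U'$ likewise. For a pencil $\Lambda\subset U$, the subspace $\Lambda\cdot U\subset\mathrm{Sym}^2U$ has dimension $2k-1$. If $\Lambda$ has no base point, this subspace maps isomorphically onto $\Pi_{2k-2}$. Let $\sigma_\Lambda:\Pi_{2k-2}\to\mathrm{Sym}^2U$ be the inverse, and let $\mathcal E$ be the linear span of all the $\sigma_\Lambda$.

**(5.2) Lemma.** *The space $\mathcal E$ contains $\mathrm{Hom}(\Pi_{2k-2},K)$.*

*Proof.* Take general $r_1,r_2\in\Pi_{k-2}$ and $c\in\mathbf C$, and put
$$\Lambda_\mu=\langle(x-c)r_1,\ (x-c-\mu)r_2\rangle .$$
The maps $m_\mu:\Lambda_\mu\cdot U\to\Pi_{2k-2}$ are invertible for small $\mu\ne0$. The image of $m_0$ is the hyperplane of polynomials vanishing at $c$. Its kernel is therefore the line spanned by
$$\kappa=r_1\cdot(xr_2)-(xr_1)\cdot r_2 .$$

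Thus $m_\mu^{-1}$ has a pole at $\mu=0$, and its leading Laurent coefficient is annihilated by $m_0$ on both sides. This coefficient is a non-zero multiple of the map $\psi\mapsto\psi(c)\kappa$. Being a limit of elements of $\mathcal E$, it lies in $\mathcal E$.

The evaluations at general points $c$ span $\Pi_{2k-2}^\vee$. The elements $\kappa$ span $K$, since the ideal of a rational normal curve is generated by the quadrics $x^i\cdot x^{j+1}-x^{i+1}\cdot x^j$. $\square$

*Proof of (5.1).* The minors span the kernel $\wedge^2U\otimes\wedge^2U'$ of the projection
$$\pi:\mathrm{Sym}^2V\to\mathrm{Sym}^2U\otimes\mathrm{Sym}^2U' .$$
This projection maps $(\Lambda\otimes\Lambda')\cdot V$ onto $(\Lambda\cdot U)\otimes(\Lambda'\cdot U')$. So by (3.3), $\pi\Sigma(L)$ contains $(\sigma_\Lambda\otimes\sigma_{\Lambda'})(f\psi)$ for every $\psi$ of bidegree $\le(k-3,k-3)$. By linearity it contains
$$(\varphi\otimes\varphi')(f\psi)\qquad\text{for all }\varphi\in\mathcal E,\ \varphi'\in\mathcal E',$$
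where $\mathcal E'$ is the analogue of $\mathcal E$ for $U'$.

By (5.2) these elements include $\kappa\otimes\varphi'\big(f(c,y)\psi(c,y)\big)$ for all $\kappa\in K$ and $c\in\mathbf C$. The polynomials $f(c,y)$ span $\Pi_{k+1}$, so the products $f(c,y)\psi(c,y)$ span $\Pi_{2k-2}$. The images of the maps $\varphi'$ span $\mathrm{Sym}^2U'$. Hence $\pi\Sigma(L)$ contains $K\otimes\mathrm{Sym}^2U'$, and by symmetry also $\mathrm{Sym}^2U\otimes K'$.

The sum of these two spaces is the kernel of the map to $\Pi_{2k-2}\otimes\Pi_{2k-2}$. The image of $\pi\Sigma(L)$ under that map contains all the $f\psi$, that is, all forms of bidegree $(2k-2,2k-2)$ vanishing on $C$. $\square$

## 6. Attaching Handles

We use the classical plumbing construction, cf. [F, Ch. III], in a form that carries a line bundle along.

Let $L_0$ be a regular bundle on a smooth curve $C_0$, with spaces of sections $U,U'$. Choose distinct points $a_i,b_i$ for $1\le i\le n$. Around them choose disjoint coordinate discs $|\xi_i|<1$ and $|\eta_i|<1$, with trivializations of $L_0$. For small $(u,v)\in\mathbf C^{2n}$, replace the $i$-th pair of discs by
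$$\{(\xi_i,\eta_i,[\lambda_0:\lambda_1]):\ |\xi_i|,|\eta_i|<1,\ \ \xi_i\lambda_1=u_i\lambda_0,\ \ \eta_i\lambda_0=v_i\lambda_1\}.$$
This gives a flat family of nodal curves. Its special fibre is $C_0$ with $a_i$ joined to $b_i$ by a rational component.

If all $h_i=u_iv_i$ are non-zero, the fibre is the smooth curve $C_h$ obtained by the identifications $\xi_i\eta_i=h_i$. The bundle of spaces $H^0(\omega)$ is pulled back from $h$-space. Hence the vector fields
$$\partial_i=u_i\frac{\partial}{\partial u_i}-v_i\frac{\partial}{\partial v_i},$$
which annihilate $h$, act on its sections. We let $\mathrm{res}_i$ be the functional $\frac1{2\pi\sqrt{-1}}\oint$ taken over a circle $|\xi_i|=\text{const}$.

Glue $\mathcal O(1)$ on the $i$-th neck to $L_0$, using the frame $\lambda_0$ near $|\xi_i|=1$ and the frame $\lambda_1$ near $|\eta_i|=1$. On each rational component this bundle has degree $1$ and its residual has degree $-1$. On the special fibre their spaces of sections are therefore $U$ and $U'$, with the same products as on $C_0$. The same holds for first order deformations of $L_0$. So the bundle on the special fibre is regular, and its space $\Sigma$ contains $\Sigma(L_0)$.

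Choose $k^2$ points $c_\nu$ outside the discs whose evaluations form a basis of $(U\otimes U')^\vee$, and twist by $[z]$. By the implicit function theorem there is a holomorphic solution $z=z(u,v)$ of $M=0$ with $z(0)=0$. We obtain a family $L(u,v)$ of regular bundles.

Using holomorphic frames for the sections, define $r_i(u,v)\in R_1$ by $r_i(s,t)=\mathrm{res}_i(st)$. Define $\beta_i,\beta_i'\in R_1$ by
$$\beta_i(s,t)=s(b_i)t(a_i),\qquad\beta'_i(s,t)=s(a_i)t(b_i).$$
We write $O(2)$ for terms of order $\ge2$ in $(u,v)$.

**(6.1) Lemma.** $r_i=u_i\beta_i-v_i\beta_i'+O(2)$.

*Proof.* Drop the index $i$. Let $s_a,s_b$ and $t_a\,d\xi,\ t_b\,d\eta$ be the local expressions of the sections. For $h\ne0$ the gluing conditions are $s_a=(u/\xi)s_b$ and $t_a=-(v/\xi)t_b$.

Denote by a superscript $+$ the part of a Laurent series with non-negative exponents. It is given by a Cauchy integral, so it is holomorphic in $(u,v)$. The gluing conditions give
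$$\begin{aligned}s_a&=s_a^++\tfrac u\xi\, s_b^+(h/\xi),& s_b&=s_b^++\tfrac v\eta\, s_a^+(h/\eta),\\ t_a&=t_a^+-\tfrac v\xi\, t_b^+(h/\xi),& t_b&=t_b^+-\tfrac u\eta\, t_a^+(h/\eta).\end{aligned}\tag{6}$$
By continuity these formulas hold for all $(u,v)$. Now read off the coefficient of $\xi^{-1}$ in $s_at_a$. $\square$

Fix $(u^0,v^0)$ with non-zero coordinates and put
$$L(\mu)=L(\mu u^0,\mu v^0),\qquad\alpha_i=u_i^0\beta_i+v_i^0\beta'_i .$$
We write $\lambda\lrcorner Q$ for the contraction of a quadric $Q$ with a functional $\lambda$.

**(6.2) Lemma.** *The space of limits $\lim_{\mu\to0}Q(\mu)$ with $Q(\mu)\in\Sigma(L(\mu))$ contains:*

i) *the space $\Sigma(L_0)$, on which contraction with each $\mathrm{res}_j$ is zero;*

ii) *for each minor $Q$ of $L_0$ and each $i$, an element $Q^{(i)}$ with $\mathrm{res}_j\lrcorner Q^{(i)}=\delta_{ij}\,\alpha_i\lrcorner Q$ for all $j$.*

*Proof.* Part i) follows from (3.2). For ii), extend $Q$ to a holomorphic family of minors $Q(u,v)$. The flow of $\partial_i$ keeps the curve $C_h$ fixed, so $\partial_iQ(u,v)\in\Sigma(L(u,v))$. By (6.1),
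$$\mathrm{res}_j\lrcorner\,\partial_iQ(u,v)=\delta_{ij}(u_i\beta_i+v_i\beta_i')\lrcorner Q+O(2).$$
Since $\partial_iQ$ vanishes at the origin, we may take $Q^{(i)}=\lim\mu^{-1}(\partial_iQ)(\mu u^0,\mu v^0)$. $\square$

## 7. Proof of the First Theorem

Suppose first that $\rho=0$. The regular pairs form a connected étale family over the moduli stack of curves. By (5.1) and (3.2), those with $\dim\Sigma(L)<\binom{g-2}2$ form a proper analytic subset. Its image in moduli has measure zero. So there is a curve to which (4.2) applies, and (2.1) follows in this case.

For $\rho>0$ we need one more lemma. As in [C-G1, §5], we use the simplicity of the abelian variety to rule out a degeneracy of the Gauss map.

**(7.1) Lemma.** *Let $C$ be a very general curve of genus $g\ge k^2$, and let $a,b\in C$ be general. As $L$ runs over the regular bundles for which $a,b$ impose independent conditions on both $U$ and $U'$, the spaces*
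$$U(-b)\otimes U'(-a)\quad\text{and}\quad U(-a)\otimes U'(-b)$$
*span $H^0(\omega_C(-a-b))$.*

*Proof.* Let $W^\circ$ be the set of these bundles. Its complement in $W$ consists of the $L$ with $h^0(L(-a-b))\ge k-1$ or $h^0(L'(-a-b))\ge k-1$. Specialize $b$ to $a$ and apply (1.1.iv). By semicontinuity the complement has dimension $\le\rho-k+1\le\rho-2$.

Let $\lambda\in T$ annihilate all the given spaces. For $L\in W^\circ$, the common annihilator of the two spaces in $(U\otimes U')^\vee$ has as a basis the evaluations $\mathrm{ev}_a$ and $\mathrm{ev}_b$. So there are unique holomorphic functions $f_1,f_2$ on $W^\circ$ with
$$\lambda-f_1(L)\,\mathrm{ev}_a-f_2(L)\,\mathrm{ev}_b\in T_LW .$$

If $\rho=0$ this vector is zero. If $\rho>0$, the functions $f_1,f_2$ extend to the normalization of the irreducible projective variety $W$, so they are constant. We then have a constant vector field tangent to $W$. It must vanish: otherwise $W$ would have a stabilizer of positive dimension in the Jacobian, which is simple. In both cases $\lambda\in\langle\mathrm{ev}_a,\mathrm{ev}_b\rangle$. $\square$

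We now show by induction on $g\ge k^2$ that some smooth curve of genus $g$ has $\dim\Sigma(C)\ge\binom{g-2}2$. The condition is open in the classical topology, so the curve can then be taken very general. With (4.2) this proves (2.1).

The case $g=k^2$ is (5.1). For the induction step, let $C_0$ be a very general curve of genus $g-1$ satisfying the inequality. Attach one handle at general points $a,b$. Let $\Sigma_\infty$ be the space of limits as $\mu\to0$ of elements of $\Sigma(C_{\mu^2})$.

We may apply (6.2) to every regular $L_0$ and every $(u^0,v^0)$ with $u^0v^0=1$, since all these choices give the same curves $C_{\mu^2}$. Consider contraction with $\mathrm{res}$ on $\Sigma_\infty$. Its kernel contains $\Sigma(C_0)$. Varying $u^0$, we see that its image contains $\beta\lrcorner Q$ and $\beta'\lrcorner Q$ for all minors $Q$ of all regular $L_0$.

For $L_0\in W^\circ$, these contractions span $U(-b)\otimes U'(-a)$ and $U(-a)\otimes U'(-b)$. By (7.1) the image has dimension at least $g-3$. Hence for small $\mu\neq 0$
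$$\dim\Sigma(C_{\mu^2})\ge\dim\Sigma_\infty\ge\binom{g-3}2+g-3=\binom{g-2}2 .$$
This completes the proof of Theorem (2.1). $\square$

## 8. Proof of the Second Theorem

Let $k\ge4$ and $\rho\le k^2-6$. Take for $(C_0,L_0)$ the pair of Section 5. Attach $\rho$ handles at general points and take $(u^0,v^0)$ general. We shall verify the hypotheses of (4.3) for $L(\mu)$ with $\mu\ne0$ small. Since this pair lies on $\mathcal W^k_g$, that proves (2.2).

**(8.1) Lemma.** i) *Multiplication by $\alpha_i$ on $R_1$ has rank $k^2-3$.*

ii) *For $i\ne j$, the $\rho$ elements $\alpha_i\alpha_j\alpha_l$ with $1\le l\le\rho$ are linearly independent.*

*Proof.* Let $E_{mn}$ be the matrix units in $R_1$. In suitable bases $\alpha_i=E_{11}+E_{22}$ and $\alpha_j=E_{33}+E_{44}$. A product of matrix units vanishes exactly when two of them share a row or a column.

Multiplication by $\alpha_i$ or by $\alpha_i\alpha_j$ commutes with conjugation by diagonal matrices. So the kernel can be computed separately on each off-diagonal unit and on the diagonal matrices. For $\alpha_i$ it is spanned by $E_{12}$, $E_{21}$ and $E_{11}-E_{22}$. For $\alpha_i\alpha_j$ it is spanned by these together with $E_{34}$, $E_{43}$ and $E_{33}-E_{44}$.

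This proves i). It also shows that multiplication by $\alpha_i\alpha_j$ has rank $k^2-6\ge\rho$ and is injective on $\langle\alpha_i,\alpha_j\rangle$. As $a_l,b_l,u_l^0,v_l^0$ vary, the elements $\alpha_l$ span $R_1$. Hence ii) holds for general choices. $\square$

The minors of $L_0$ span $R_2^\vee$, and the map $Q\mapsto\alpha_i\lrcorner Q$ is the transpose of multiplication by $\alpha_i$. From (5.1), (6.2) and (8.1.i) we get
$$\dim\Sigma(L(\mu))\ge\binom{k^2-2}2+\rho(k^2-3)=\binom{g+1}2-(3g-3)-\binom{\rho+1}2 .$$
This is hypothesis a).

For b) we need the second fundamental form. Differentiate the transition functions of $L(u,v)$ along $\partial_j$. With a suitable sign convention in Serre duality, we get the tangent vectors
$$e_j=\mathrm{res}_j+\sum_\nu(\partial_jz_\nu)\,\mathrm{ev}_\nu .$$
They form a basis of the tangent space to $W$ on $C_h$. By (4),
$$A_{ij}(s,t)=\partial_ir_j(s,t)+\sum_\nu(\partial_jz_\nu)\,\mathrm{ev}_\nu\big(\partial_i(st)\big).\tag{7}$$
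The right side is holomorphic in $(u,v)$ also at the origin. By (6.1),
$$A_{ij}=\delta_{ij}(u_i\beta_i+v_i\beta_i')+O(2).\tag{8}$$

**(8.2) Lemma.** *The function $A_{ii}^3$, with values in $R_3$, has order exactly $4$ at the origin.*

*Proof.* Drop the index $i$, and let $\gamma$ be the coefficient of $u^2$ in $A_{ii}$. Since $\beta^2=\beta'^2=0$, the cubic term of $A_{ii}^3$ vanishes, and the coefficient of $u^3v$ is $6\beta\beta'\gamma$. The order does not depend on the frames. So it suffices to show, for some choice of frames, that $\gamma(s,t)\ne0$ for
$$s=(x-x(a))(x-x(b)),\qquad t=(y-y(a))(y-y(b)).$$

Restrict to the axis on which $u$ is the only non-zero parameter. Extend $s$ and $t$ to families $s(u)$, $t(u)$ with $s_b^+(0)=0$ and $t_a^+(0)=0$, and include these in the frames. By (6) they are holomorphic sections on $C_0$ of $L_0[z(u)]$ and of its residual. Hence
$$s(u)t(u)=st+u\dot\omega+\cdots\in H^0(\omega_{C_0}).$$

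The vector $e_i$ annihilates all products of sections. With (6.1) this gives $\sum_\nu z_\nu'(0)\,\mathrm{ev}_\nu=-\beta$ on $H^0(\omega_{C_0})=U\otimes U'$. Thus $L_0[z(u)]$ moves in the direction $-\beta$, and (7) gives $\gamma(s,t)=-\beta(\dot\omega)$.

It remains to compute $\dot\omega$. Let $D$ and $D'$ be the divisors cut on $C_0$ by $x=x(b)$ and by $y=y(a)$. They are reduced and disjoint. Put
$$\phi=\frac1{(x-x(b))(y-y(a))}.$$
The functional $\omega\mapsto\mathrm{Res}_D(\phi\,\omega)$ vanishes on $U(-b)\otimes U'$. By the residue theorem it also vanishes on $U\otimes U'(-a)$. So it is a multiple of $\beta$.

This functional is not zero. Otherwise the polar part of $\phi$ along $D$ would be that of an element of $H^0(\mathcal O(D))=\langle1,\ 1/(x-x(b))\rangle$, and $y$ would be constant on $D$.

Up to rescaling $\varepsilon$, our first order deformation is therefore the twist by the transition function $1+\varepsilon\phi$ around $D$. It has a section equal to $(1-\varepsilon\phi)s$ near $D$ and to $s$ elsewhere. Its residual has a section equal to $t$ near $D$ and to $(1-\varepsilon\phi)t$ elsewhere. Their product is $(1-\varepsilon\phi)st$.

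Other extensions of $s$ and $t$ change $\dot\omega$ by an element of $s\otimes U'+U\otimes t$, on which $\beta$ vanishes. So $\beta(\dot\omega)$ is a non-zero multiple of
$$\beta(\phi st)=\beta\big(x-x(a),\ y-y(b)\big)\ne0.\qquad\square$$

Put $B=\mu^{-1}A(\mu u^0,\mu v^0)$. By (8) we have $B=\mathrm{diag}(\alpha_1,\dots,\alpha_\rho)+O(\mu)$. By (8.2) and the generality of $(u^0,v^0)$, each $B_{ii}^3$ has order exactly $1$ in $\mu$.

Suppose that b) fails for a sequence $\mu\to0$. Then there are symmetric matrices $q=q(\mu)$ of norm $1$ with $BqBqB=0$, and we may assume that they converge to some $q^0$. The $(i,j)$ entry of the equation reads
$$\sum_lq_{il}q_{lj}\,\alpha_i\alpha_l\alpha_j=O(\mu).\tag{9}$$
By (8.1.ii) this gives
$$q_{il}q_{lj}=O(\mu)\qquad\text{for all } l \text{ and all } i\ne j.\tag{10}$$

So each row of $q^0$ has at most one non-zero entry. Since $\alpha_i^2\alpha_l\ne0$ for $l\ne i$, the diagonal entries of (9) now show that $q^0$ is diagonal. Say $q^0_{11}\ne0$. Then (10) gives $q_{1j}=O(\mu)$ for $j\ne1$.

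Consequently the first column of $qB$ has entries $q_{11}B_{11}+O(\mu^2)$, $O(\mu),\dots,O(\mu)$. The $(1,1)$ entry of $BqBqB={}^t(qB)\,B\,(qB)$ is therefore
$$q_{11}^2B_{11}^3+O(\mu^2).$$
This is non-zero for small $\mu\ne0$, a contradiction. So b) holds, and Theorem (2.2) is proved. $\square$

## References

[A-M] Andreotti, A., Mayer, A.L.: On period relations for abelian integrals on algebraic curves. *Ann. Sc. Norm. Sup. Pisa* **21** (1967), p. 189–238.

[ACGH] Arbarello, E., Cornalba, M., Griffiths, P., Harris, J.: *Geometry of Algebraic Curves I.* Springer, 1985.

[Be] Beauville, A.: Prym varieties and the Schottky problem. *Invent. Math.* **41** (1977), p. 149–196.

[Ber] Bertram, A.: An existence theorem for Prym special divisors. *Invent. Math.* **90** (1987), p. 669–671.

[CM1] Casalaina-Martin, S.: Cubic threefolds and abelian varieties of dimension five. II. arXiv:math/0605666.

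[CM2] Casalaina-Martin, S.: Singularities of theta divisors in algebraic geometry. arXiv:1207.1042.

[C-G1] Ciliberto, C., van der Geer, G.: The moduli space of abelian varieties and the singularities of the theta divisor. arXiv:math/9911127.

[C-G2] Ciliberto, C., van der Geer, G.: Andreotti–Mayer loci and the Schottky problem. arXiv:math/0701353.

[D] Debarre, O.: Variétés de Prym et ensembles d'Andreotti et Mayer. *Duke Math. J.* **60** (1990), p. 599–630.

[E-H1] Eisenbud, D., Harris, J.: Limit linear series: basic theory. *Invent. Math.* **85** (1986), p. 337–371.

[E-H2] Eisenbud, D., Harris, J.: Irreducibility and monodromy of some families of linear series. *Ann. Sci. École Norm. Sup.* **20** (1987), p. 65–87.

[F] Fay, J.: *Theta Functions on Riemann Surfaces.* Lecture Notes in Math. 352, Springer, 1973.

[F-L] Fulton, W., Lazarsfeld, R.: On the connectedness of degeneracy loci and special divisors. *Acta Math.* **146** (1981), p. 271–283.

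[Gi] Gieseker, D.: Stable curves and special divisors: Petri's conjecture. *Invent. Math.* **66** (1982), p. 251–275.

[Gr] Green, M.: Quadrics of rank four in the ideal of a canonical curve. *Invent. Math.* **75** (1984), p. 85–104.

[G-SM] Grushevsky, S., Salvati Manni, R.: The loci of abelian varieties with points of high multiplicity on the theta divisor. arXiv:0805.4148.

[K-S] Kempf, G., Schreyer, F.-O.: A Torelli theorem for osculating cones to the theta divisor. *Compositio Math.* **67** (1988), p. 343–353.

[M-P] Meng, F., Popa, M.: The generic vanishing conjecture and singularities of theta divisors. arXiv:2611.24361.
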